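# The Sharp Convergence Rate of the Moment-SOS Hierarchy via Differentiable Exact Augmented Lagrangians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how fast the moment-sum-of-squares (SOS) hierarchy converges for polynomial optimization. We assume the Archimedean condition, and that the active constraint gradients are linearly independent at the global minimizers. Neither strict complementarity nor a second-order condition is imposed. We prove that the error of the relaxation of order $r$ is $O(r^{-4})$, and that the exponent cannot be improved, either on a sphere or on the square. To our knowledge, the best exponent previously available was $2$, even for these two sets. We first use a differentiable exact augmented Lagrangian, the merit function of the SQP method of Na, Anitescu and Kolar, to replace the problem by a smooth nonnegative function on a hypercube. Its penalty parameter does not depend on the accuracy. We then certify this function through the Fefferman–Phong decomposition. The resulting certificates are of Putinar type, and the bounds contain no logarithmic factors.

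**Keywords:** Polynomial optimization · Moment-SOS hierarchy · Positivstellensatz · Augmented Lagrangian · Exact penalty

## 1 Introduction

We study the polynomial optimization problem

$$
f_{\min}=\min_{x\in S} f(x),\qquad S=\{x\in\mathbb R^n:\ c(x)=0,\ g(x)\ge 0\},\tag{1}
$$

where $f$, $c=(c_1,\dots,c_\ell)$ and $g=(g_1,\dots,g_m)$ are polynomials and $S$ is compact. Let $Q_r(S)$ be the set of polynomials

$$
\sigma_0+\sum_{i=1}^m\sigma_i g_i+\sum_{j=1}^{\ell}q_jc_j,
$$

where the $\sigma_i$ are SOS, the $q_j$ are arbitrary, and every summand has degree at most $2r$. Lasserre's hierarchy [15] computes, by semidefinite programming, the lower bounds

$$
f_r=\sup\{\gamma:\ f-\gamma\in Q_r(S)\}\le f_{\min}.\tag{2}
$$

Problem (1) includes tensor norms, optimal power flow, and optimization over rotations and orthogonal frames. The hierarchy (2) is a standard way to certify global optimality for such problems, and $r$ determines its cost. Under the Archimedean condition, $f_r\to f_{\min}$ by Putinar's theorem [22].

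The worst-case order of $f_{\min}-f_r$ has remained open even for the simplest sets. On the sphere the known bound is $O(r^{-2})$ [8]. On the hypercube the known upper bound is $O(r^{-2}\log^3r)$ [12], while the known lower bound is $\Omega(r^{-8})$ [4]. The existing analyses have three main components.

(a) A rate is proved on a simple set by smoothing $f$ with a nonnegative polynomial kernel. Such a kernel has second moment of order at least $r^{-2}$, which limits the exponent to $2$.

(b) On sets with corners, the kernel produces products of constraints. These are not allowed in $Q_r(S)$, and removing them has so far weakened the rate.

(c) A general set is reduced to a simple one by penalizing the constraints. The penalty grows with the required accuracy, which weakens the rate again.

We replace all three components. For (c), we take the central tool of Na, Anitescu and Kolar [19], an augmented Lagrangian that is both differentiable and exact. There it is used to monitor a stochastic SQP method. Here its two properties give a nonnegative function on a hypercube whose derivatives are bounded independently of the accuracy. For (a), we smooth the square roots in a Fefferman–Phong decomposition of this function. This permits a sign-changing kernel and gives error $O(r^{-4})$. For (b), we remove products of constraints at the same order. Together these steps give

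$$
f_{\min}-f_r=O(r^{-4})
$$

whenever the linear independence constraint qualification (LICQ) holds at the global minimizers (Theorem 2). Two quartic examples show that this order is attained (Theorem 3).

### 1.1 Literature review

For general sets, Nie and Schweighofer [21] obtained a logarithmic rate, and Baldi and Mourrain [2] the first polynomial one. Baldi, Mourrain and Parusiński [3] proved $O(r^{-1/10})$ under a constraint qualification. Tran and Toh [26] obtained $O(r^{-1})$ under such a condition for the larger hierarchy that allows products of constraints. Heijmans-Kuryatnikova, Vera and Zuluaga [13] improved the general degree bounds by lifting the problem to a hypercube. We use a lifting of the same kind, but with an exact penalty.

For special sets, the kernel method gives $O(r^{-2})$ on the sphere [8] and the ball [23]. It gives the same rate on the simplex [23] and the hypercube [16] when products of constraints are allowed. Without products, Baldi and Slot [4] proved $O(r^{-1})$ on the hypercube, and Gribling, de Klerk and Vera [12] improved this to $O(r^{-2}\log^3 r)$.

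Faster convergence is known under additional conditions on $f$. Nie [20] proved finite convergence when LICQ, strict complementarity and second-order sufficiency hold at every global minimizer. Bach and Rudi [1] proved exponential convergence on the torus under a nondegeneracy condition. Their method is the closest to ours: they decompose $f$ into squares of smooth functions and truncate the factors. Without nondegeneracy, smooth factors need not exist. We use instead the $C^{1,1}$ factors of Fefferman and Phong [9], in the refined form due to Lerner and Morimoto [17].

Differentiable exact augmented Lagrangians go back to Fletcher [10] and to Di Pillo and Grippo [7]. Multiplier functions for inequalities appear in Glad and Polak [11]. Lemma 1 below is a version of their classical exactness property, adapted to our lifting.

**Structure of the paper:** Section 2 constructs the exact augmented Lagrangian. Section 3 treats the hypercube, and Section 4 treats general sets. Sections 5 and 6 contain the lower bounds and conclusions. Two proofs are given in the appendix.

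**Notation:** We write $\|\cdot\|$ for the Euclidean norm and $Q(S)=\bigcup_rQ_r(S)$. The hypercube $\mathbb B=[-1,1]^N$ is described by the constraints $w_i=1-z_i^2\ge0$, and $w_I=\prod_{i\in I}w_i$. The norm $\|\cdot\|_\infty$ is the supremum over $\mathbb B$ or over the torus $\mathbb T^N$, according to context. For a function $\Phi$ on $\mathbb B$, we let $|\Phi|_4$ be the $C^4(\mathbb T^N)$ norm of $\Phi(\cos\theta_1,\dots,\cos\theta_N)$. The symbol $C_N$ denotes a constant that depends only on $N$ and may change between occurrences.

## 2 Lifting with a Differentiable Exact Augmented Lagrangian

We work under two assumptions.

**Assumption 1.** The set $S$ is nonempty, and $R^2-\|x\|^2\in Q(S)$ for some $R>0$.

**Assumption 2.** At every global minimizer $x^\star$ of (1), the gradients $\nabla c_j(x^\star)$, $1\le j\le \ell$, together with the gradients $\nabla g_i(x^\star)$ for which $g_i(x^\star)=0$, are linearly independent.

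Assumption 1 is the usual Archimedean condition. Assumption 2 allows infinitely many minimizers, and it allows $S$ to be singular away from them.

Under Assumption 1, for every polynomial $q$ there is a constant $a$ with $a-q\in Q(S)$ [18, Section 5.2]. We may therefore rescale $x$, and multiply each $g_i$ by a positive constant, so that $1-\|x\|^2$ and all $1-g_i$ lie in $Q(S)$. This changes neither (2) nor Assumption 2. Since

$$
1-x_i^2=1-\|x\|^2+\sum_{j\ne i}x_j^2,\qquad g_i(1-g_i)=(1-g_i)^2g_i+g_i^2(1-g_i),
$$

there is an $r_0$ such that

$$
1-x_i^2\in Q_{r_0}(S),\qquad g_i(1-g_i)\in Q_{r_0}(S)\qquad\text{for all }i.\tag{3}
$$

We lift (1) to the box $B=[-1,1]^n\times[0,1]^m$. For $z=(x,t)$, define the residual

$$
e(z)=\big(c(x),\,g(x)-t\big).
$$

Let $Z^\star\subset B$ be the compact set of points $(x^\star,g(x^\star))$, where $x^\star$ ranges over the global minimizers.

Writing $t_i=s_i^2$ and $u=(x,s)$ turns (1) into the equality-constrained problem of minimizing $f(x)$ subject to $\tilde e(u):=e(x,s_1^2,\dots,s_m^2)=0$. Let $G(u)$ be the Jacobian of $\tilde e$, and let $\mathcal L(u,\lambda)=f(x)+\lambda^T\tilde e(u)$. The merit function used in [19] is

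$$
\mathcal L_{\mu,\nu}(u,\lambda)=\mathcal L(u,\lambda)+\frac\mu2\|\tilde e(u)\|^2+\frac\nu2\|G(u)\nabla_u\mathcal L(u,\lambda)\|^2.\tag{4}
$$

The first penalty is a polynomial combination of the constraints, so it can be absorbed in a certificate. The second is not, and we choose $\lambda$ to make it vanish. If $J(x)$ is the Jacobian of $(c,g)$, then

$$
G\nabla_u\mathcal L=J\nabla f+\Gamma(z)\lambda,\qquad \Gamma(z):=GG^T=JJ^T+4\,\mathrm{diag}(0,t).\tag{5}
$$

These expressions depend on $s$ only through $t$.

The matrix $\Gamma$ is positive definite on $Z^\star$. Indeed, if $\eta^T\Gamma\eta=0$, then $J^T\eta=0$ and $\eta$ vanishes on the inactive constraints, so $\eta=0$ by Assumption 2. Choose a smooth function $\chi$ that is compactly supported in $\{\det\Gamma\neq0\}$ and equals $1$ near $Z^\star$. Define

$$
\lambda(z)=-\chi(z)\Gamma(z)^{-1}J(x)\nabla f(x),\qquad
\Phi_\mu(z)=f(x)+\lambda(z)^Te(z)+\frac\mu2\|e(z)\|^2 .\tag{6}
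$$

Both functions are smooth on $\mathbb R^{n+m}$. Near $Z^\star$ in $B$, the function $\Phi_\mu$ is (4) evaluated at the multiplier that annihilates the second penalty.

**Lemma 1.** *Under Assumptions 1 and 2, there is a finite $\mu>0$ such that $\Phi_\mu\ge f_{\min}$ on $B$.*

*Proof.* Suppose not. Then for every integer $k\ge1$ there is $z_k=(x_k,t_k)\in B$ with $\Phi_k(z_k)<f_{\min}$. Since $f+\lambda^Te$ is bounded on $B$, we have $e_k:=e(z_k)\to0$. Along a subsequence, $z_k\to\bar z=(\bar x,\bar t)$ with $\bar x\in S$ and $f(\bar x)\le f_{\min}$. Hence $\bar z\in Z^\star$.

Let $u_k=(x_k,\sqrt{t_k})\to\bar u$. The derivative of $\eta\mapsto\tilde e(u+G(u)^T\eta)$ at $(u,\eta)=(\bar u,0)$ is the invertible matrix $\Gamma(\bar z)$. For large $k$, the implicit function theorem gives $\eta_k\to0$ such that $u_k'=u_k+G(u_k)^T\eta_k$ satisfies $\tilde e(u_k')=0$. The expansion $0=e_k+\Gamma(z_k)\eta_k+O(\|\eta_k\|^2)$ shows that $\|\eta_k\|=O(\|e_k\|)$.

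The $x$-part of $u'_k$ lies in $S$. With $\lambda_k=\lambda(z_k)$, Taylor's formula therefore gives

$$
f_{\min}\le\mathcal L(u_k',\lambda_k)\le \mathcal L(u_k,\lambda_k)+\eta_k^TG(u_k)\nabla_u\mathcal L(u_k,\lambda_k)+O(\|e_k\|^2).
$$

For large $k$ we have $\chi(z_k)=1$, so the middle term vanishes by (5) and (6). The constant in the last term does not depend on $k$. Thus $\Phi_k(z_k)\ge f_{\min}$ for large $k$, a contradiction. ∎

## 3 Warm-up: The Hierarchy on the Hypercube

We now certify a smooth nonnegative function on $\mathbb B$, using three lemmas. The first says that a polynomial which is small in the uniform norm can be absorbed, at the price of a constant factor in the degree.

**Lemma 2.** *If $E$ is a polynomial of degree at most $r$, where $r\ge1$, then $E+7^N\|E\|_\infty\in Q_{3Nr}(\mathbb B)$.*

*Proof.* We may assume $\|E\|_\infty\le1$. Let $\pi$ be the Chebyshev probability measure on $[-1,1]$, and let $T_k$ be the Chebyshev polynomials. The kernel

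$$
W(x,y)=1+2\sum_{k=1}^{3r}T_k(x)T_k(y)
$$

reproduces polynomials of degree at most $3r$ in $L^2(\pi)$. For $|x|\le1$ it satisfies $\int W(x,y)^2d\pi(y)=W(x,x)\le6r+1$.

Let $D(\theta)=(2r+1)^{-1}\sum_{|k|\le r}e^{\mathrm ik\theta}$, and define

$$
U(\cos\theta,\cos\varphi)=D(\theta-\varphi)+D(\theta+\varphi)-D(\theta-\varphi)D(\theta+\varphi).
$$

The right side is even in $\theta$ and in $\varphi$, so $U$ is a polynomial of degree at most $2r$ in each variable. Since $D(0)=1$, we have $U(x,x)=1$. Since $|D|\le1$ and $D$ has mean square $1/(2r+1)$, we also have $\int U(x,y)^2d\pi(y)\le9/(2r+1)$ for $|x|\le 1$.

Put $\mathbf U=\prod_i\sqrt r\,U(z_i,y_i)$ and $\mathbf W=\prod_i W(z_i,y_i)/\sqrt r$. The polynomial $y\mapsto E(y)\prod_iU(z_i,y_i)$ has degree at most $3r$ in each variable, so

$$
E(z)=\int E(y)\,\mathbf U\,\mathbf W\,d\pi^N(y).
$$

Consequently,

$$
E+\frac12\int(\mathbf U^2+\mathbf W^2)\,d\pi^N=\frac12\int\Big[(\mathbf U+E(y)\mathbf W)^2+(1-E(y)^2)\mathbf W^2\Big]d\pi^N.\tag{7}
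$$

The right side is an SOS in $z$ of degree at most $6Nr$.

Each of $\int\mathbf U^2d\pi^N$ and $\int\mathbf W^2d\pi^N$ has the form $\prod_ih(z_i)$. Here $h$ is a univariate SOS of degree at most $6r$, with $h\le7$ on $[-1,1]$. By the Markov–Lukács theorem [25, Theorem 1.21.1], $7-h(x)=\sigma_0+(1-x^2)\sigma_1$ with SOS $\sigma_0,\sigma_1$ and summands of degree at most $6r$. Hence

$$
7^N-\prod_ih(z_i)=\sum_{i=1}^N7^{N-i}\big(7-h(z_i)\big)\prod_{j<i}h(z_j)\in Q_{3Nr}(\mathbb B).
$$

Adding half of each of these two identities to (7) proves the claim. ∎

The second lemma is the source of the exponent $4$.

**Lemma 3.** *Let $a\in C^4(\mathbb T^N)$ be nonnegative, and let $r\ge1$. There are at most $C_N$ real trigonometric polynomials $\psi_j$, of degree at most $r$ in each variable, such that*

$$
\Big\|a-\sum_j\psi_j^2\Big\|_\infty\le C_N\|a\|_{C^4}\,r^{-4},\qquad \|\nabla^2\psi_j\|_\infty^2\le C_N\|a\|_{C^4}.
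$$

*Proof.* See Appendix A.1. ∎

The substitution $z_i=\cos\theta_i$ turns squares on the torus into terms $\sigma w_I$, which may contain products of constraints. The third lemma removes these products.

**Lemma 4.** *Let $I\subseteq\{1,\dots,N\}$ and $M\ge0$, and let $\sigma$ be an SOS. Suppose that $\sigma w_I\le Mw_iw_k$ on $\mathbb B$ for all distinct $i,k\in I$. Then, for each $r\ge1$, there is $P\in Q_{\deg\sigma/2+C_Nr}(\mathbb B)$ with $\|\sigma w_I-P\|_\infty\le C_NMr^{-4}$.*

*Proof.* See Appendix A.2. ∎

**Theorem 1 (Certificates on the hypercube).** *Let $\Phi$ be $C^4$ near $\mathbb B$ and nonnegative on $\mathbb B$. Let $P$ be a polynomial of degree at most $r$, where $r\ge1$. Then*

$$
P+C_N\big(|\Phi|_4\,r^{-4}+\|P-\Phi\|_\infty\big)\in Q_{C_Nr}(\mathbb B).
$$

*Proof.* Apply Lemma 3 to $a(\theta)=\Phi(\cos\theta_1,\dots,\cos\theta_N)$. Decompose each $\psi_j$ by parity:

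$$
\psi_{j,I}(\theta)=2^{-N}\sum_{\epsilon\in\{\pm1\}^N}\Big(\prod_{i\in I}\epsilon_i\Big)\psi_j(\epsilon_1\theta_1,\dots,\epsilon_N\theta_N).
$$

The average of $\psi_j^2$ over all sign changes is $\sum_I\psi_{j,I}^2$, and $a$ is invariant under sign changes. Therefore

$$
\Big\|a-\sum_{j,I}\psi_{j,I}^2\Big\|_\infty\le C_N|\Phi|_4\,r^{-4}.\tag{8}
$$

The function $\psi_{j,I}$ is odd in the variables indexed by $I$ and even in the others. Thus $\psi_{j,I}=b_{j,I}(z)\prod_{i\in I}\sin\theta_i$, where $z_i=\cos\theta_i$ and $b_{j,I}$ is a polynomial of degree at most $Nr$. In particular, $\psi_{j,I}^2=b_{j,I}^2w_I$.

Let $i,k\in I$ be distinct. Then $\psi_{j,I}$ vanishes whenever $\sin\theta_i=0$ or $\sin\theta_k=0$. Integrating its mixed derivative from the nearest such values of $\theta_i$ and $\theta_k$ gives

$$
|\psi_{j,I}|\le C_N\|\nabla^2\psi_j\|_\infty|\sin\theta_i\sin\theta_k|.
$$

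Hence $b_{j,I}^2w_I\le C_N|\Phi|_4\,w_iw_k$ on $\mathbb B$, and Lemma 4 applies to every term in (8). We obtain $\Pi\in Q_{C_Nr}(\mathbb B)$ with $\|\Phi-\Pi\|_\infty\le C_N|\Phi|_4r^{-4}$. Applying Lemma 2 to $E=P-\Pi$ and adding $\Pi$ completes the proof. ∎

If $f$ has degree $d\ge1$ and $S=\mathbb B$, we may take $P=\Phi=f-f_{\min}$. Bernstein's inequality bounds $|\Phi|_4$ by $C_Nd^4(f_{\max}-f_{\min})$. Thus, for $r\ge C_Nd$,

$$
f_{\min}-f_r\le C_N\,(d/r)^4\,(f_{\max}-f_{\min}).
$$

This improves on [4, 12]. It also improves the exponent in [16], although products of constraints are allowed there.

## 4 The Hierarchy on a General Feasible Set

We return to (1). An affine change in $t$ identifies $B$ with $\mathbb B$, where $N=n+m$. Up to positive factors, the constraints describing $B$ are $1-x_i^2\ge0$ and $t_i(1-t_i)\ge0$. In this section, the constants implicit in $O(\cdot)$ may depend on $f,c,g$, but not on the order.

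### 4.1 The construction of the certificate

Given an integer $k\ge1$, we proceed in four steps.

**Step 1: Fix the penalty parameter.** Choose $\mu$ as in Lemma 1 and put $\Phi=\Phi_\mu-f_{\min}$. This function is smooth, nonnegative on $B$, and independent of $k$.

**Step 2: Approximate the multiplier.** Since $\lambda$ is smooth, Jackson's theorem gives a polynomial vector $\lambda_k$ of degree $O(k)$ with $\sup_B\|\lambda_k-\lambda\|=O(k^{-4})$. Define

$$
P_k=f-f_{\min}+\lambda_k^Te+\frac\mu2\|e\|^2 .
$$

Then $\deg P_k=O(k)$ and $\sup_B|P_k-\Phi|=O(k^{-4})$.

**Step 3: Certify on the box.** By Theorem 1, there is $\varepsilon_k=O(k^{-4})$ such that

$$
P_k+\varepsilon_k\in Q_{O(k)}(B).\tag{9}
$$

**Step 4: Remove the lifted variables.** Substitute $t=g(x)$ in (9).

### 4.2 Convergence analysis

**Theorem 2 (Convergence rate of the hierarchy).** *Under Assumptions 1 and 2, there is a constant $C$ such that, for all sufficiently large $r$,*

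$$
0\le f_{\min}-f_r\le Cr^{-4}.
$$

*Proof.* The substitution in Step 4 maps SOS polynomials to SOS polynomials, and it multiplies degrees by at most $\max\{1,\max_i\deg g_i\}$. By (3), it maps the constraints of $B$ into $Q_{r_0}(S)$. Hence (9) gives

$$
P_k(x,g(x))+\varepsilon_k\in Q_{O(k)}(S).
$$

Since $e(x,g(x))=(c(x),0)$, we have $P_k(x,g(x))=f-f_{\min}+\sum_jq_jc_j$ for polynomials $q_j$ of degree $O(k)$. The last sum may be subtracted within $Q_{O(k)}(S)$. Therefore $f-f_{\min}+\varepsilon_k\in Q_{Ak}(S)$ for a constant $A$ and all $k\ge1$. Taking $k=\lfloor r/A\rfloor$ proves the theorem. ∎

Theorem 2 applies to every polynomial objective on spheres, balls, simplices, hypercubes and Stiefel manifolds, with their standard descriptions. By weak duality, it also bounds the error of the moment relaxation. In comparison with [20], it drops two of the three local optimality conditions, and gives a rate in place of finite convergence.

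The next result shows what exactness contributes. It uses the ordinary quadratic penalty in the same construction, and it needs no constraint qualification.

**Proposition 1.** *Let Assumption 1 hold. Suppose that, for some $\kappa\ge1$ and $A>0$,*

$$
\operatorname{dist}(x,S)^\kappa\le A\max_{i,j}\{|c_j(x)|,-g_i(x),0\}\qquad\text{on }[-1,1]^n.
$$

*Then $f_{\min}-f_r=O(r^{-2/\kappa})$.*

*Proof.* On $B$ we have $t\ge0$, so the maximum above is at most $\|e(z)\|$. As $f$ is Lipschitz on the cube, $f\ge f_{\min}-A_1\|e\|^{1/\kappa}$ on $B$ for some $A_1$. Minimizing over the value of $\|e\|$ shows that, for some $A_2$ and every $\mu\ge1$,

$$
\Phi:=f-f_{\min}+\mu\|e\|^2+A_2\,\mu^{-1/(2\kappa-1)}\ge0\quad\text{on }B.
$$

This polynomial has fixed degree, and $|\Phi|_4=O(\mu)$. Theorem 1 and Step 4 give

$$
f_{\min}-f_r=O\big(\mu r^{-4}+\mu^{-1/(2\kappa-1)}\big).
$$

Take $\mu=r^{4-2/\kappa}$. ∎

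Even for $\kappa=1$, the growing penalty limits this argument to the exponent $2$. The exact augmented Lagrangian keeps $\mu$ fixed and retains the exponent $4$.

Assumption 2 cannot simply be omitted from Theorem 2. For $f=1-x^2$ on $\{(1-x^2)^3\ge0\}$, Stengle [24] proved that the error is $\Omega(r^{-2})$.

## 5 Lower Bounds

We show that Theorem 2 is sharp. It is classical that the lowest-order Taylor term at a zero can obstruct an SOS representation, and quantitative arguments of this kind appear in [4, 24]. The following lemma measures the obstruction at a zero of order four.

**Lemma 5.** *Let $H$ be a quartic form on $\mathbb R^d$. Let $\phi$ satisfy $\phi(y)=H(y)+O(\|y\|^5)$ near $0$ and $\phi(y)\le A\|y\|^4$ everywhere. Let $p:\mathbb R^d\to\mathbb R^M$ be smooth, with*

$$
\|p(y)\|^2=\phi(y)+\delta^4r^{-4}\qquad\text{for some }0\le\delta\le1.
$$

*Suppose that, for each unit vector $v$, the map $\theta\mapsto p(\theta v)$ is a finite linear combination of exponentials $e^{\mathrm i\omega\theta}$ with real $|\omega|\le r$. Then the quadratic Taylor term $p_2$ of $p$ at $0$ satisfies*

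$$
\big|H(v)-\|p_2(v)\|^2\big|\le C\delta\qquad\text{for all }\|v\|=1,
$$

*where $C$ depends only on $A$.*

*Proof.* Let $p_k$ be the Taylor term of degree $k$. Fix a Schwartz function $K$ on $\mathbb R$ whose Fourier transform equals $1$ on $[-1,1]$. Convolution with $rK(r\,\cdot)$ reproduces $\theta\mapsto p(\theta v)$, so

$$
p_k(v)=\frac{r^{k+1}}{k!}\int K^{(k)}(-r\theta)\,p(\theta v)\,d\theta .
$$

Since $\|p(\theta v)\|\le r^{-2}+\sqrt A\,\theta^2$, it follows that $\|p_k(v)\|\le Cr^{k-2}$ for $k\le4$.

Comparing the terms of degrees $0$, $2$ and $4$ in $\|p\|^2$ gives

$$
\|p_0\|=\delta^2r^{-2},\qquad \|p_1\|^2=-2\langle p_0,p_2\rangle,\qquad H=\|p_2\|^2+2\langle p_1,p_3\rangle+2\langle p_0,p_4\rangle .
$$

The first two identities give $\|p_1(v)\|\le C\delta/r$. The last two terms of the third identity are then $O(\delta)$ and $O(\delta^2)$, respectively. ∎

**Theorem 3 (Sharpness).** *For each of the following problems, $f_{\min}-f_r=\Theta(r^{-4})$ as $r\to\infty$.*

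*(a) The set is $S=\{x\in\mathbb R^5:\|x\|^2=1\}$, and*

$$
f(x)=x_1^2x_2^2+x_2^2x_3^2+x_3^2x_1^2+x_4^4-4x_1x_2x_3x_4 .
$$

*(b) The set is $S=\{x\in\mathbb R^2:1-x_1^2\ge0,\ 1-x_2^2\ge0\}$, and $f(x)=(1-x_1^2)(1-x_2^2)$.*

*Proof.* Both problems satisfy Assumptions 1 and 2, so Theorem 2 gives the upper bounds. In both, $f_{\min}=0$. Suppose that $f+\delta^4r^{-4}\in Q_r(S)$ with $0\le\delta\le1$. It suffices to bound $\delta$ below by a positive constant.

(a) As a polynomial in $x_1,\dots,x_4$, the objective is the Choi–Lam form $H$, which is nonnegative but not an SOS [6]. Parametrize the sphere by

$$
x(y)=\Big(\frac{\sin\|y\|}{\|y\|}\,y,\ \cos\|y\|\Big),\qquad y\in\mathbb R^4.
$$

On the sphere the certificate reads $f+\delta^4r^{-4}=\sum_jq_j^2$, with $\deg q_j\le r$. Lemma 5 applies to $p(y)=(q_j(x(y)))_j$ and $\phi(y)=H(y)(\sin\|y\|/\|y\|)^4$. Thus, uniformly on unit vectors, $H$ is within $C\delta$ of a sum of squares of quadratic forms. The cone of such sums is closed and does not contain $H$. Hence $\delta$ is bounded below.

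(b) Substitute $x_i=\cos y_i$ in the certificate $\sigma_0+\sigma_1(1-x_1^2)+\sigma_2(1-x_2^2)$. It becomes $\|p(y)\|^2$, where each component of $p$ has one of the forms

$$
q(\cos y_1,\cos y_2),\qquad \sin y_1\,q(\cos y_1,\cos y_2),\qquad \sin y_2\,q(\cos y_1,\cos y_2),
$$

and has total trigonometric degree at most $r$. Lemma 5 applies with $\phi=\sin^2y_1\sin^2y_2$ and $H=y_1^2y_2^2$.

Only components of the first form have a quadratic Taylor term, and they are even in each variable. Hence $p_2(y)=\alpha y_1^2+\beta y_2^2$ for some vectors $\alpha,\beta$. The two coordinate directions give $\|\alpha\|^2\le C\delta$ and $\|\beta\|^2\le C\delta$. The diagonal direction then gives

$$
\tfrac14\le\tfrac14\|\alpha+\beta\|^2+C\delta\le2C\delta .
$$

Again $\delta$ is bounded below. ∎

Problem (b) is the example for which Baldi and Slot [4] proved the bound $\Omega(r^{-8})$. Theorem 3 determines its exact order.

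## 6 Conclusions

We determined the worst-case convergence order of the moment-SOS hierarchy for a fixed Archimedean problem that satisfies LICQ at its global minimizers. The order is $r^{-4}$, and it is attained by quartic objectives on a sphere and on the square. A differentiable exact augmented Lagrangian reduces the problem to a hypercube with a fixed penalty parameter, so the rate on the hypercube carries over without loss.

Our constants grow at least exponentially with the dimension. The results therefore do not replace the bounds of [8] when $r$ is comparable to $n$, and a fourth-order bound with polynomial dependence on $n$ would be of interest. We have also not determined the sharp rate under constraint qualifications weaker than LICQ.

## A Proofs of Section 3

### A.1 Proof of Lemma 3

We use the following form of the Fefferman–Phong decomposition; see also [5].

**Theorem A.1 (Lerner and Morimoto [17, Theorem 3.1.1]).** *Let $a\ge0$ be a $C^{3,1}$ function on $\mathbb R^N$ with $\nabla^4a\in L^\infty$. Then $a$ is a sum of at most $C_N$ squares $b_j^2$ of $C^{1,1}$ functions satisfying*

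$$
\|\nabla^2b_j\|_{L^\infty}^2+\|\nabla(\nabla b_j\otimes\nabla^2b_j)\|_{L^\infty}+\|\nabla^2(b_j\nabla^2b_j)\|_{L^\infty}\le C_N\|\nabla^4a\|_{L^\infty}.
$$

Fix finitely many smooth functions $\chi_\alpha$ on $\mathbb T^N$ with $\sum_\alpha\chi_\alpha^2=1$, each supported in an open cube of side less than $2\pi$. Regard $\chi_\alpha^2a$ as a compactly supported function on $\mathbb R^N$, and apply Theorem A.1. The factors vanish outside its support, so they extend periodically with the same bounds.

We obtain $a=\sum_jb_j^2$ on $\mathbb T^N$, with at most $C_N$ terms. For each $b=b_j$, the left side of the estimate in Theorem A.1 is at most $M:=C_N\|a\|_{C^4}$.

Let $K$ be a real Schwartz function on $\mathbb R^N$ whose Fourier transform is supported in the unit ball and equals $1$ near the origin. Then $\int K=1$, and all moments of $K$ of positive order vanish. Put $K_r(y)=r^NK(ry)$ and $\psi=K_r*b$. This is a trigonometric polynomial of degree at most $r$ in each variable, and $\|\nabla^2\psi\|_\infty\le C_N\sqrt M$.

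Taylor's formula and the vanishing first moments give

$$
\psi(\theta)-b(\theta)=\int K_r(y)\int_0^1(1-\tau)\,\nabla^2b(\theta-\tau y)[y,y]\,d\tau\,dy.\tag{10}
$$

In particular, $|\psi-b|\le C_N\sqrt M\,r^{-2}$.

We next bound $b(\psi-b)$. Let $\mathcal A$ be the $C^{1,1}$ representative of $b\nabla^2b$, and let $\mathcal B$ be the Lipschitz representative of $\nabla b\otimes\nabla^2b$. For $\xi=\theta-\tau y$,

$$
b(\theta)=b(\xi)+\tau\nabla b(\xi)^Ty+O(\sqrt M\|y\|^2).
$$

Hence, for almost every $(\tau,y)$,

$$
\begin{aligned}
b(\theta)\nabla^2b(\xi)[y,y]
&=\mathcal A(\xi)[y,y]+\tau\mathcal B(\xi)[y,y,y]+O(M\|y\|^4)\\
&=\mathcal A(\theta)[y,y]+\tau\big(\mathcal B(\theta)-\nabla\mathcal A(\theta)\big)[y,y,y]+O(M\|y\|^4),
\end{aligned}
$$

with constants that depend only on $N$. The quadratic and cubic forms in $y$ integrate to zero against $K_r$. Multiplying (10) by $b(\theta)$ therefore gives $|b(\psi-b)|\le C_NMr^{-4}$. Finally,

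$$
|\psi^2-b^2|\le2|b(\psi-b)|+|\psi-b|^2\le C_NMr^{-4}.
$$

Summing over $j$ completes the proof. ∎

### A.2 Proof of Lemma 4

Let $\rho=4r+3$, and define the polynomial $F$ by

$$
F(\sin^2\theta)=\frac{\sin\rho\theta}{\rho\sin\theta}.
$$

It has the odd degree $2r+1$, all its roots lie in $(0,1)$, and $F(0)=1$. Thus $F\ge1$ on $(-\infty,0]$ and $F<0$ on $[1,\infty)$. On $(0,1]$ we have

$$
|F(\xi)|\le\min\{1,(\rho^2\xi)^{-1/2}\}.
$$

It follows that the polynomial $h(\xi)=(1-F(\xi)^5)/\xi$ is nonnegative on $\mathbb R$, and hence is an SOS. Its degree is $O(r)$.

We argue by induction on $|I|$. If $|I|\le1$, take $P=\sigma w_I$. Otherwise choose distinct $i,k\in I$, and put $\xi=(w_i+w_k)/2$, which lies in $[0,1]$ on $\mathbb B$. Then

$$
\sigma w_I=\tfrac12\sigma h(\xi)w_i^2\cdot w_{I\setminus\{i\}}+\tfrac12\sigma h(\xi)w_k^2\cdot w_{I\setminus\{k\}}+\sigma w_IF(\xi)^5.\tag{11}
$$

Since $w_iw_k\le\xi^2$ and $|F|^5\le F^4$ on $[0,1]$, the last term satisfies

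$$
|\sigma w_IF(\xi)^5|\le M\xi^2F(\xi)^4\le M\rho^{-4}\qquad\text{on }\mathbb B.
$$

The first two terms of (11) are nonnegative on $\mathbb B$, and their sum is $\sigma w_I(1-F(\xi)^5)\le2\sigma w_I$. Each therefore satisfies the hypothesis of the lemma with a smaller index set, the constant $2M$, and an SOS coefficient of degree $\deg\sigma+O(r)$. The induction has depth at most $N$, which gives the stated bounds on the order and the error. ∎
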